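\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\LOCAL}{\textsf{LOCAL}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\ind}{in}
\DeclareMathOperator{\err}{err}

\title{Faster Deterministic Distributed Maximal Matching\\ and Edge Coloring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give deterministic \LOCAL{} algorithms for maximal matching and for $(2\Delta-1)$-edge coloring that take $\tO(\log^{3/2} n)$ rounds. Ghaffari and Grunau solved these two problems, together with maximal independent set (MIS) and $(\Delta+1)$-vertex coloring, in $\tO(\log^2 n)$ rounds [STOC'23] and later in $\tO(\log^{5/3} n)$ rounds [FOCS'24], which was the best bound known. We also solve both problems in $\tO(\log\Delta\cdot\log n)$ rounds, improving on $O(\log^2\Delta\cdot\log n)$. The coloring algorithm needs only $(3/2+\eps)\Delta$ colors. Finally, we compute a constant approximation of maximum matching in $O(\log n)$ rounds, improving on $\tO(\log^{4/3} n)$. We do not improve the bound for MIS or for vertex coloring.

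\medskip
The earlier algorithms use a low-diameter clustering to shorten a rounding process whose running time is quadratic in its number of steps. We avoid this quadratic cost. For large degrees, the clusters can do essentially all of the rounding, because an edge has only two endpoints. For the small degrees that remain, we spend $\tO(\log n)$ rounds on each halving of the maximum degree.
\end{abstract}

\section{Introduction}

Maximal independent set (MIS), maximal matching, $(\Delta+1)$-vertex coloring and $(2\Delta-1)$-edge coloring are the four standard symmetry-breaking problems of distributed computing. As a function of the number of nodes, the best deterministic bounds for all four have recently come from one source, a reduction to MIS. This paper gives direct algorithms for the two problems on edges, and they are faster by a polynomial factor in $\log n$.

\paragraph{Distributed Model:} We use Linial's \LOCAL{} model~\cite{Lin92}. The network is a simple graph $G=(V,E)$ with $n$ nodes, which carry distinct $O(\log n)$-bit identifiers. In each synchronous round, every node exchanges messages of any length with its neighbors and computes without restriction. The nodes know a number $N$ with $n\le N\le\poly(n)$. For edge coloring, and for running times that mention $\Delta$, they also know an upper bound $\Delta\ge2$ on the degrees. The notation $\tO(\cdot)$ hides a factor $\poly(\log\log n)$.

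\subsection{State of the Art}

\paragraph{Bounds in terms of $n$.} Randomized algorithms solve all four problems in $O(\log n)$ rounds~\cite{Lub86,II86}. Deterministic polylogarithmic algorithms were found first for maximal matching~\cite{HKP01}, then for edge coloring~\cite{FGK17}, and then for the other two problems~\cite{RG20}. Ghaffari and Grunau~\cite{GG23} combined clustering with local rounding and obtained $\tO(\log^2 n)$ rounds for all four. In~\cite{GG24} they reduced this to $\tO(\log^{5/3} n)$. To our knowledge, no better bound was known for any of the four. Deterministic algorithms for MIS and for maximal matching need $\Omega(\log n/\log\log n)$ rounds~\cite{BBH21}.

\paragraph{Bounds in terms of $\Delta$ and $n$.} Local rounding gives $O(\log^2\Delta\cdot\log n)$ rounds for maximal matching~\cite{Fis20}, for coloring~\cite{GK21} and for MIS~\cite{FGG23}. Edge coloring with $2\Delta-1$ colors is also possible in $O(\log^{12}\Delta+\log^* n)$ rounds~\cite{BBKO22}, and with $(3/2+\eps)\Delta$ colors in $\tO(\log^2\Delta\cdot\log n)$ rounds~\cite{BMN25}.

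\subsection{Our Results}

\paragraph{Faster maximal matching.} Our main result is the following.

\begin{theorem}\label{thm:mm}
A maximal matching can be computed deterministically in
\[
\tO\big(\min\{\log\Delta,\sqrt{\log n}\}\cdot\log n\big)
\]
rounds of the \LOCAL{} model. In particular, $\tO(\log^{3/2} n)$ rounds suffice on every graph.
\end{theorem}

\paragraph{Faster edge coloring.} The same bound holds for edge coloring, even with fewer than $2\Delta-1$ colors.

\begin{theorem}\label{thm:ec}
For every constant $\eps>0$, a proper edge coloring with at most $(3/2+\eps)\Delta$ colors can be computed deterministically in $\tO(\min\{\log\Delta,\sqrt{\log n}\}\cdot\log n)$ rounds of the \LOCAL{} model. In particular, a $(2\Delta-1)$-edge coloring can be computed in $\tO(\log^{3/2} n)$ rounds.
\end{theorem}

\paragraph{Faster approximate maximum matching.} One step of our matching algorithm also improves the $\tO(\log^{4/3} n)$ bound of~\cite{GG23} for approximate matching. This is a short consequence of a theorem of Brandt, Maus, Narayanan, Schager and Uitto~\cite{BMN25}.

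\begin{theorem}\label{thm:approx}
A constant approximation of maximum matching can be computed deterministically in $O(\log n)$ rounds of the \LOCAL{} model.
\end{theorem}

\paragraph{What remains open.} The natural goal is $\tO(\log n)$ rounds for MIS, and hence for all four problems. We fall short of it in two ways. Our exponent is $3/2$. Also, the main theorems of~\cite{GG23,GG24} cover MIS, vertex coloring and the list version of edge coloring, and for these the best bound is still $\tO(\log^{5/3} n)$.

\subsection{Other Related Work}

(1) Our clustering is a derandomization of that of Miller, Peng and Xu~\cite{MPX13}. The method, namely fixing head starts bit by bit inside a doubling recursion, is due to Ghaffari and Grunau~\cite{GG24}. We claim no new idea there, and include a proof of the form that we need.

(2) The saturating matching algorithm of~\cite{BMN25}, also known as hypergraph sinkless orientation, is essential to Theorems~\ref{thm:mm} and~\ref{thm:approx}. It has been applied to degree splitting~\cite{MNS26} and, on a bipartite double cover, to $(\Delta+1)$-edge coloring of bipartite graphs~\cite{BBN26}.

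(3) Edge coloring by repeated degree splitting appears in~\cite{GS17,GHK20}. We use the path contraction scheme of~\cite{GHK20}, with a different orientation step and a different kind of guarantee. Letting every vertex choose the one cluster in which it takes part is reminiscent of vertex partitioning in massively parallel matching algorithms~\cite{CLM18}.

\section{Our Approach}

\subsection{The previous methods and their barriers}

With the techniques of~\cite{GG24}, one can spend $\tO(k\log n)$ rounds to partition the graph into clusters of diameter $O(k)$ so that each node sees $2^{O(L)}$ clusters, where $L=(\log n)/k$. As in~\cite{GG23}, the clusters can then round a fractional solution until its nonzero values are at least $2^{-O(L)}$. Local rounding finishes the job in $\tO(L^2)$ rounds. This has to be repeated in each of $O(\log n)$ iterations, so the total is $\tO((k+L^2)\log n)$. The best choice of $k$ gives the exponent $5/3$. We replace $L^2$ by $L$ and take $k\approx\sqrt{\log n}$.

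\subsection{Large degrees: rounding by the clusters alone}

Assign each edge to the cluster of its endpoint of larger degree, its \emph{head}. Clusters then compete only for the other endpoints, the \emph{tails}. Instead of rounding edges, we let each tail choose one cluster. If the heads have degree at least $2^{CL}$ for a large constant $C$, the effect of these choices on a head is concentrated. So each cluster can fix good choices for its own nodes without coordinating with the others. After that, the clusters hold disjoint bipartite instances and solve them exactly. An iteration takes $O(k)$ rounds, and $O(\log n)$ iterations bring the maximum degree down to $2^{O(L)}$. For edge coloring, the clusters simply divide the edges into subgraphs of degree $2^{O(L)}$.

\subsection{Small degrees: nearly logarithmic time per halving}

For matching, we reduce the maximum degree by a constant factor in $\tO(\log n)$ rounds. One call to the algorithm of~\cite{BMN25} gives each high-degree node a pool of $\tO(\log n)$ neighbors, with no node in too many pools. We then derandomize a slow matching process on the pool edges, so that \emph{every} node with many high-degree neighbors loses a constant fraction of them. The danger is that the pools of these neighbors are used up by other nodes. We therefore cap the rate at which a pool can shrink, which allows an exponential potential. A second call to~\cite{BMN25} matches the high-degree nodes that remain.

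For edge coloring, we split the edges in two and recurse, $\log\Delta$ levels deep. The known algorithms take about $\eps^{-1}\log n$ rounds for one split with relative error $\eps$ at every node~\cite{GHK20,MNS26}. Taking $\eps\approx1/\log\Delta$ leads to $\log^2\Delta\cdot\log n$ rounds. We allow a node to have a large error in any one level, and control only the sum of its errors. For this we give a weighted split that bounds an exponential moment of the errors, in time nearly linear in the exponent.

\section{Preliminaries}

\subsection{Definitions and Basic Inequalities}

Logarithms written $\log$ are to base $2$, and $\ee$ is Euler's number. We may assume that $N$ exceeds any fixed constant. All auxiliary graphs have $\poly(N)$ nodes with $O(\log N)$-bit identifiers, and are simulated on $G$. A fractional matching is a nonnegative vector $x$ on the edges in which each node $v$ has \emph{load} $\sum_{e\ni v}x_e\le1$.

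Let $Y$ be a sum of independent random variables with values in $[0,b]$. For $\gamma\in(0,1]$ and $a>0$,
\begin{equation}\label{eq:bern}
\Pr\big[|Y-\E Y|>\gamma\E Y+a\big]\le 2\exp(-\gamma a/(3b)).
\end{equation}
Indeed, with $z=\gamma\E Y+a$, Bernstein's inequality gives the bound $2\exp(-z^2/(2b\E Y+2bz/3))$, and $\E Y\le z/\gamma$.

\subsection{The local rounding framework}

We need local rounding for polynomials of small degree. The next lemma is a variant of the results of Harris~\cite{Har19} and of Faour et al.~\cite{FGG23}. It rests on weighted defective coloring.

\begin{fact}[\cite{Kuh09,KS18,FGG23}]\label{fact:def}
Given nonnegative edge weights and $\delta\in(0,1]$, one can deterministically color the nodes with $O(\delta^{-2})$ colors, in $O(\delta^{-2}+\log^* N)$ rounds, so that the monochromatic edges carry at most a $\delta$ fraction of the total weight.
\end{fact}

\begin{lemma}\label{lem:round}
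Let $F=A+B$ be a multilinear polynomial of degree at most $t$. Here $A$ is affine, and $B$ consists of terms of degree at least two with nonnegative coefficients. Suppose that each variable is held by a node that knows all terms containing it, and that the variables of a term are within distance $R\geq 1$ of each other. Let $p\in(0,1/2]$ and $\eps\in(0,1]$. In $R\cdot\poly(t,1/\eps,\log(1/p))\cdot\log^* N$ rounds, one can deterministically find a $0/1$ vector $x$ with
\[
F(x)\le\E_p[F]+\eps\,\E_p[B],
\]
where $\E_p$ denotes expectation over independent bits that equal $1$ with probability $p$.
\end{lemma}

\begin{proof}
Let $m=\lceil t\ln(1/p)\rceil$ and $g=p^{-1/m}\le\ee^{1/t}$. Start with all variables equal to $p$. In each of $m$ steps, every variable is either multiplied by $g$ or set to $0$, so the final vector is integral. Put $\kappa_j=(1+\eps)^{1-j/m}$. It suffices to make step $j$, which turns $x$ into $x'$, satisfy
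\[
A(x')+\kappa_jB(x')\le A(x)+\kappa_{j-1}B(x).
\]
Define $\delta=\Theta(\eps/m)$ by $1+\ee\delta=(1+\eps)^{1/m}$. Give each pair of variables a weight equal to the total value, at $x$, of the terms of $B$ that contain both. The weights sum to at most $t^2B(x)$. Apply Fact~\ref{fact:def} with $\delta/t^2$. The terms containing two variables of the same color then have total value at most $\delta B(x)$. After the step, their value is at most $g^t\delta B(x)\le\ee\delta B(x)$.

Let $B_1$ be the sum of the other terms of $B$. The function $A+\kappa_jB_1$ is affine in the variables of any one color. Go through the colors in order. A variable of the current color is set to $0$ if its partial derivative is nonnegative, and is multiplied by $g$ otherwise. The function never increases. Hence $A(x')+\kappa_jB(x')\le A(x)+\kappa_j(1+\ee\delta)B(x)$, as required.
\end{proof}

When we apply the lemma to a polynomial with squares, we first replace $x_i^2$ by $x_i$.

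\subsection{The matching and coloring subroutines}

We use the following deterministic \LOCAL{} algorithms as black boxes.

\begin{fact}[\cite{BMN25}]\label{fact:hall}
Consider a bipartite graph with known sides, and let $r\ge1$. If all left degrees are at least $2r$ and all right degrees are at most $r$, then a matching that covers every left node can be computed in $O(\log N)$ rounds.
\end{fact}

\begin{fact}[\cite{Fis20}]\label{fact:fis}
A maximal matching can be computed in $O(\log^2\Delta\cdot\log N)$ rounds, and a $3$-approximate maximum matching in $O(\log^2\Delta+\log^* N)$ rounds.
\end{fact}

\begin{fact}[\cite{PR01}]\label{fact:pr}
A $(2\Delta-1)$-edge coloring can be computed in $O(\Delta+\log^* N)$ rounds.
\end{fact}

\begin{fact}[\cite{BMN25}]\label{fact:32}
For constant $\eps>0$, a $(3/2+\eps)\Delta$-edge coloring can be computed in $\tO(\log^2\Delta\cdot\log N)$ rounds.
\end{fact}

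Fact~\ref{fact:32} is stated in~\cite{BMN25} for $\Delta>1/\eps$. For smaller $\Delta$ it follows from the $O(\Delta^2\log N)$-round $3\Delta/2$-edge coloring of the same paper.

\section{Clustering}

\begin{theorem}\label{thm:cluster}
In $\tO(\log^{3/2} n)$ rounds, one can deterministically partition $V$ into clusters with the following properties.
\begin{enumerate}
\item Any two nodes of a cluster are within distance $O(\sqrt{\log n})$ in $G$.
\item Every closed neighborhood meets at most $D=2^{O(\sqrt{\log N})}$ clusters, where $D$ depends only on $N$.
\end{enumerate}
\end{theorem}

The proof uses a sampling lemma in the style of~\cite{GG24}, which we prove in Appendix~\ref{app:sample}.

\begin{lemma}\label{lem:sample}
Let $\eps\in(0,1/2]$ and $2^{\eps s}\ge200/\eps$, and put $s'=(1/2+3\eps)s$. Let $\mathcal A$ be an indexed family of node sets with sizes in $(2^{s'},2^s]$, each known to a node within distance $R$ of all its elements. In $sR\cdot\poly(1/\eps)\cdot\log^* N$ rounds, one can deterministically find $X\subseteq V$ such that $1\le|A\cap X|\le2^{s'}$ for all but a $2^{-\eps s}$ fraction of the sets $A\in\mathcal A$.
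\end{lemma}

\paragraph{Head starts.} Put
\[
J=\lceil\tfrac12\log\log N\rceil,\qquad k=2^J,\qquad R=5k+2,\qquad \eps=\tfrac1{6J},\qquad s_j=(\tfrac12+3\eps)^j\log N.
\]
For $j\le J$ we have $2^{-j}\log N\le s_j\le\ee\,2^{-j}\log N$. Given $h\colon V\to\mathbb Z_{\ge0}$, consider the nodes at distance exactly $r$ from $u$, and let $A_h(u,r)$ be the set of those among them on which $h$ is largest. Call $u$ \emph{$j$-good for $h$} if $|A_h(u,r)|\le2^{s_j}$ for all $r\le R$. Every node is $0$-good for $h\equiv0$.

The function $h$ defines a partition: each node $w$ joins the center $c$ that minimizes $\dist(w,c)-5h(c)$, with ties broken by identifier.

\begin{claim}\label{clm:head}
If $h<k$ everywhere, then each node is within distance $5k$ of its center. If in addition $u$ is $J$-good, then the nodes within distance $2$ of $u$ have at most $(R+1)2^{s_J}$ different centers.
\end{claim}

\begin{proof}
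Let $c$ be the center of $w$. Comparing $c$ with $w$ itself gives $\dist(w,c)\le5k$. If $\dist(u,w)\le2$, then $r=\dist(u,c)\le R$. Every node $c'$ at distance $r$ from $u$ has $\dist(w,c')\le\dist(w,c)+4$. So if $h(c')>h(c)$, then $w$ would prefer $c'$. Hence $c\in A_h(u,r)$.
\end{proof}

\paragraph{The recursion.} The procedure $\textsc{Cover}(j,h,U)$ receives a function $h<2^j$ and a set $U$ of nodes that are $j$-good for $h$. If $j=J$, it computes the partition defined by $h$, and declares all nodes of $U$ \emph{served} by this partition. If $j<J$, it performs the following steps twice.
\begin{enumerate}
\item Let $U'$ be the set of unserved nodes of $U$. Apply Lemma~\ref{lem:sample}, with $s=s_j$, to those sets $A_h(u,r)$ with $u\in U'$ and $r\le R$ that have more than $2^{s_{j+1}}$ elements.
\item Put $h'=2h+\mathbf 1_X$, and let $U''$ consist of the nodes of $U'$ that are $(j+1)$-good for $h'$.
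\item Call $\textsc{Cover}(j+1,h',U'')$.
\end{enumerate}

\begin{claim}\label{clm:cover}
A call at level $j$ leaves at most a fraction $f_j=\frac14N^{-\eps2^{-j-1}}$ of $U$ unserved.
\end{claim}

\begin{proof}
We use downward induction, the case $j=J$ being clear. The set $A_{h'}(u,r)$ equals $A_h(u,r)\cap X$ if that is nonempty, and equals $A_h(u,r)$ otherwise. So Lemma~\ref{lem:sample} gives
\[
|U'\setminus U''|\le(R+1)2^{-\eps s_j}|U'|\le f_{j+1}|U'|.
\]
The last inequality and the hypothesis of the lemma hold for large $N$, because $\eps2^{-j}\log N\ge\sqrt{\log N}/(12J)$. Each of the two repetitions therefore leaves a fraction at most $2f_{j+1}$ of $U'$ unserved, and $(2f_{j+1})^2=f_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cluster}]
Call $\textsc{Cover}(0,0,U)$ a total of $2/\eps=12J$ times, each time with $U$ the set of unserved nodes. By Claim~\ref{clm:cover}, every node is served. Level $j$ is called $12J\cdot2^j$ times, and each call spends $\tO(s_jR)$ rounds outside its recursive calls. The total is $\tO(k\log N)$.

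The calls produce $12Jk$ partitions. Label each node with the index of the partition that served it and with its center in that partition. The clusters are the classes of equal labels, and Property~1 follows from Claim~\ref{clm:head}. Now fix a node $w$ and one of the partitions. If that partition served some node $u$ in the closed neighborhood of $w$, then the whole neighborhood is within distance $2$ of $u$. By Claim~\ref{clm:head}, the partition contributes at most $(R+1)2^{s_J}$ labels to the neighborhood. So we may take $D=12Jk(R+1)2^{s_J}$.
\end{proof}

\section{Matching}

\subsection{Approximate Matching}

We begin with Theorem~\ref{thm:approx}, which shows in a simple setting how Fact~\ref{fact:hall} sparsifies a graph.

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Let $Q$ and $K$ be the least powers of two with $Q\ge N$ and $K\ge4\log Q$. Compute a fractional matching as in~\cite{Fis20}: start from $x_e=1/Q$, and in each of $\log Q$ rounds double every edge whose endpoints both have load at most $1/2$. The nodes of load more than $1/2$ then form a vertex cover $T$, so $|T|$ is at least the size of a maximum matching.

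For each $i$ with $2^i\ge2K$, in parallel, consider the edges of value $2^{-i}$. Each $u\in T$ divides its edges of this value into \emph{left groups} of size exactly $2^i/K$, omitting fewer than $2^i/K$ edges. Each node $w$ divides its edges of this value into \emph{right groups} of size $2^i/(2K)$, of which one may be smaller. An edge $uw$ in a left group of $u$ joins that group to the right group of $w$ containing it. Fact~\ref{fact:hall} selects one edge for every left group, using every right group at most once. Give the selected edges the value $1/K$, and the other edges of this class the value $0$.

Now all nonzero values are at least $1/K$. Every load is at most $1+2+(\log Q)/K\le4$, and each $u\in T$ has load at least $1/2-(\log Q)/K\ge1/4$. Dividing by $4$ gives a fractional matching of size at least $|T|/32$, whose support has maximum degree at most $4K$. The support contains a matching of at least two thirds of that size, and Fact~\ref{fact:fis} approximates it in $O(\log^2K+\log^* N)$ rounds.
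\end{proof}

\subsection{Maximal Matching: Large Degrees}

\begin{lemma}\label{lem:large}
Given the partition of Theorem~\ref{thm:cluster}, one can deterministically compute in $O(\log^{3/2} n)$ rounds a matching such that the unmatched nodes induce a graph of maximum degree less than $\Lambda=2400D^2\log N$.
\end{lemma}

\begin{proof}
Let $H$ be the graph induced by the currently unmatched nodes. Degrees below refer to $H$. Let $U$ be the set of nodes of degree at least $\Lambda$, and let $E'$ be the set of edges of $H$ with an endpoint in $U$. We show how to remove a $1/160$ fraction of $E'$ in $O(\sqrt{\log n})$ rounds. No edge ever enters $E'$, so $O(\log n)$ repetitions prove the lemma.

\paragraph{A fractional matching.} Orient each edge of $E'$ toward its endpoint of larger degree, breaking ties by identifier. All heads lie in $U$. An edge $e$ with head $u$ gets the value $x_e=1/\deg(u)\le1/\Lambda$ and the weight $w_e=\ind(u)$, the in-degree of $u$. The edges leaving a node have total value at most $1$. The edges entering $u$ have total value $\lambda_u=\ind(u)/\deg(u)\le1$.

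\paragraph{Tails choose clusters.} For a node $v$ and a cluster $C$, let $x(v,C)$ be the total value of the edges with tail $v$ and head in $C$. It is positive for at most $D$ clusters. Let the nodes choose clusters independently: $v$ chooses each such $C$ with probability
\[
q(v,C)=\frac{x(v,C)}2+\frac1{2D},
\]
and chooses none with the remaining probability. For an edge $e$ with tail $v$ and head in $C$, put $y_e=x_e/q(v,C)$ if $v$ chooses $C$, and $y_e=0$ otherwise. Then $\E y_e=x_e$ and $y_e\le2D/\Lambda$. For every outcome, the edges leaving $v$ have total $y$-value at most $2$.

For $u\in U$ and a cluster $C'$, let $Y_{u,C'}$ be the total $y$-value of the edges from $C'$ to $u$. It is a sum of independent variables, and depends only on the choices of the nodes in $C'$. By~\eqref{eq:bern},
\begin{equation}\label{eq:head}
|Y_{u,C'}-\E Y_{u,C'}|\le\tfrac12\E Y_{u,C'}+\tfrac1{100D}
\end{equation}
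fails with probability at most $2\exp(-\Lambda/(1200D^2))\le2N^{-2}$. So each cluster $C'$ can find, by exhaustive search, choices for its own nodes that satisfy~\eqref{eq:head} for all $u$. All clusters do this in parallel. Summing~\eqref{eq:head} over the at most $D$ clusters next to $u$, we see that the edges entering $u$ have total $y$-value between $\lambda_u/2-1/100$ and $2$.

\paragraph{Exact rounding in the clusters.} Give every node a head copy and a tail copy. Then $y/2$ is a fractional matching in the resulting bipartite graph. Each tail copy has edges of positive value to at most one cluster, so the support of $y$ splits into node-disjoint parts, one per cluster. Each cluster computes a maximum-weight matching of its part. Let $P$ be the union of these matchings, and let $W$ be its weight. The bipartite matching polytope is integral, so
\[
W\ge\frac12\sum_{u\in U}\ind(u)\Big(\frac{\lambda_u}2-\frac1{100}\Big)
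=\frac14\sum_{u\in U}\frac{\ind(u)^2}{\deg(u)}-\frac{|E'|}{200}\ge\frac{|E'|}{10}.
\]
The last step is Cauchy--Schwarz, with $\sum_{u\in U}\ind(u)=|E'|$ and $\sum_{u\in U}\deg(u)\le2|E'|$.

\paragraph{Back to $H$.} As a subgraph of $H$, the set $P$ has maximum degree $2$. Apply Lemma~\ref{lem:round}, with $p=1/8$ and $\eps=1$, to
\[
F(z)=-\sum_{e\in P}w_ez_e+\sum_{\{e,f\}\subseteq P\text{ adjacent}}(w_e+w_f)z_ez_f.
\]
This takes $O(\log^* N)$ rounds and gives $F(z)\le-W/8+2\cdot2W/64=-W/16$. The selected edges that have no selected neighbor form a matching of weight at least $-F(z)\ge|E'|/160$. Adding it to the output removes all edges that enter its heads, and the number of these edges equals its weight.
\end{proof}

\subsection{Maximal Matching: Small Degrees}

In this subsection we fix
\begin{gather*}
\alpha=\tfrac1{600},\qquad \theta=\tfrac4\alpha\ln N,\qquad K=\lceil\theta\log\log N\rceil,\\
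t=\lceil\log K\rceil+10,\qquad p=\tfrac1{100K^2},\qquad c=\tfrac\alpha{24}.
\end{gather*}
For large $N$ we have $K\ge\theta$ and $2t\theta\alpha\le K$.

\begin{lemma}\label{lem:hit}
Let $H$ have maximum degree at most $d$, where $d\ge64K$, and let $U$ be the set of nodes of degree at least $d/8$. In $\tO(\log n)$ rounds, one can deterministically compute a matching of $H$ such that every node with at least $d/3$ neighbors in $U$ has at least $cd$ matched neighbors.
\end{lemma}

\begin{proof}
We first build the pools, then define a process on them, and then derandomize it.

\paragraph{Pools.} Each $u\in U$ forms $K$ disjoint left groups of $\lfloor d/(8K)\rfloor$ incident edges. Each node $w$ divides its incident edges into $32K$ right groups of size at most $\lceil d/(32K)\rceil$. An edge $uw$ in a left group of $u$ joins that group to the right group of $w$ containing it. Since $d\ge64K$, we have $\lfloor d/(8K)\rfloor\ge2\lceil d/(32K)\rceil$. So Fact~\ref{fact:hall} gives each $u\in U$ a \emph{pool} $P(u)$ of $K$ distinct neighbors, with every node in at most $32K$ pools.

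The edges $uw$ with $w\in P(u)$ are the \emph{pool edges}. They form a graph of maximum degree at most $33K$. Let $E(u)$ be the set of pool edges with an endpoint in $P(u)$. Then $|E(u)|\le33K^2$, and each pool edge lies in at most $64K$ of the sets $E(u)$.

\paragraph{The process.} We build the matching in $800K$ steps. In a step, a pool edge is \emph{live} if both its endpoints are unmatched, and each live edge $e$ gets a bit $x_e$. We set $x_e=0$ for the other edges. The edge $e$ joins the matching if all of the following hold:
\begin{enumerate}
\item $x_e=1$;
\item no edge adjacent to $e$ has bit $1$;
\item for each $u$ with $e\in E(u)$, fewer than $t$ other edges of $E(u)$ have bit $1$.
\end{enumerate}
By the third condition, at most $2t$ nodes of any pool are matched in one step, whatever the bits are. The indicator that $e$ joins lies between $x_e-r_e(x)$ and $x_e$, where
\[
r_e(x)=x_e\Big(\sum_{f\text{ adjacent to }e}x_f+\sum_{u:\,e\in E(u)}\ \sum_{\substack{S\subseteq E(u)\setminus\{e\}\\|S|=t}}\ \prod_{f\in S}x_f\Big).
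\]
Our parameters give
\begin{equation}\label{eq:re}
\E_p[r_e]\le p\big(66Kp+64K(33K^2p)^t\big)\le p/8.
\end{equation}

\paragraph{The potential.} Let $v$ be a node whose set $A_v$ of neighbors in $U$ has size at least $d/3$. Let $g_v$ be the fraction of $A_v$ that is matched. Let $h_v$ be the average, over $u\in A_v$, of the fraction of $P(u)$ that is matched. We call $v$ \emph{open} as long as $g_v+h_v\le1/2$. After step $j$, put
\[
\psi_v=\alpha h_v-g_v+\frac j{800K}
\]
if $v$ was open at the start of that step, and leave $\psi_v$ unchanged otherwise. Initially $\psi_v=0$. We will choose the bits so that $\Phi=\sum_v\exp(\theta\psi_v)$ never increases.

This suffices. It gives $\psi_v\le(\ln N)/\theta=\alpha/4$ at all times. A node that is still open after the last step would have $\psi_v\ge1/2$, so every node stops being open at some point. At that point $h_v>1/2-g_v$ and $\alpha h_v-g_v\le\alpha/4$. Hence $g_v\ge\alpha/(4+4\alpha)\ge\alpha/8$, and $v$ has at least $\alpha d/24=cd$ matched neighbors.

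\paragraph{A pessimistic estimator.} Fix a step and an open node $v$. Let $\Pi_v$ be the set of pairs $(u,w)$ such that $u\in A_v$, $w\in P(u)$ and $uw$ is live. Since $v$ is open, $|\Pi_v|\ge K|A_v|/2$. Define
\begin{gather*}
L_v=\frac1{|A_v|}\sum_{(u,w)\in\Pi_v}x_{uw},\qquad
B_v=\frac1{|A_v|}\sum_{(u,w)\in\Pi_v}r_{uw}(x),\\
W_v=\frac1{K|A_v|}\sum_{u\in A_v}\sum_{w\in P(u)}\sum_{e\ni w}x_e.
\end{gather*}
Let $\gamma$ be the number of pairs of $\Pi_v$ whose edge joins the matching, divided by $|A_v|$. Then $L_v-B_v\le\gamma\le L_v$, and $g_v$ grows by at least $\gamma$. Let $\beta$ be the increase of $h_v$. Then $\beta\le W_v$. Also $\beta\le2t/K$, so $\theta\alpha\beta\le1$.

We use $\ee^z\le1+2z$ for $z\in[0,1]$ and $\ee^{-z}\le1-z+z^2/2$ for $z\ge0$. They give
\[
\ee^{\theta\alpha\beta-\theta\gamma}\le\ee^{-\theta\gamma}+2\theta\alpha\beta
\le F_v:=1-\theta L_v+\theta B_v+\tfrac12\theta^2L_v^2+2\theta\alpha W_v.
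\]
The polynomial $F_v$ has degree at most $t+1$, and its terms of degree at least two have nonnegative coefficients.

Let $\mu=\E_p[L_v]$, so $Kp/2\le\mu\le Kp$. By~\eqref{eq:re}, $\E_p[B_v]\le\mu/8$. Also $\E_p[W_v]\le33Kp\le66\mu$. An edge occurs in at most two pairs, so the coefficients of $L_v$ are at most $6/d$. Hence the linear part of $L_v^2$ has expectation at most $6\mu/d$, and its quadratic part has expectation at most $\mu^2$. If we count all terms of degree at least two twice, the expectation of $F_v$ is at most
\[
1-\theta\mu\Big(1-\frac14-\theta\mu-\frac{3\theta}d-132\alpha\Big)\le1-\frac{\theta\mu}4\le1-\frac\theta{800K}.
\]
Here we used $\theta\mu\le\theta Kp\le1/8$, $3\theta/d\le1/8$ and $132\alpha\le1/4$.

\paragraph{Local rounding.} Apply Lemma~\ref{lem:round}, with $\eps=1$, to $\sum_{v\text{ open}}\exp(\theta\psi_v)F_v$. With the resulting bits, the contribution of the open nodes to $\Phi$ is multiplied by at most $\ee^z(1-z)\le1$, where $z=\theta/(800K)$. The variables of a term are within constant distance, and both $t$ and $\log(1/p)$ are $O(\log\log N)$. So a step takes $\poly(\log\log n)$ rounds, and there are $800K=\tO(\log n)$ steps.
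\end{proof}

\begin{lemma}\label{lem:small}
A maximal matching can be computed deterministically in $\tO(\log\Delta\cdot\log n)$ rounds.
\end{lemma}

\begin{proof}
Suppose that the unmatched nodes induce a graph $H$ of maximum degree at most $d$, with $d\ge64K$. Apply Lemma~\ref{lem:hit} and remove the matched nodes. Let $T$ be the set of remaining nodes whose degree still exceeds $(1-c)d$. Note that $T\subseteq U$.

A node of $T$ has lost fewer than $cd$ neighbors, so it had fewer than $d/3$ neighbors in $U$. It therefore still has at least $d/2$ neighbors outside $U$. Nodes outside $U$ have degree less than $d/8$. So Fact~\ref{fact:hall}, applied to the remaining edges between $T$ and the complement of $U$, matches all of $T$.

The maximum degree is now at most $(1-c)d$. After $O(\log\Delta)$ such phases it is below $64K$, and Fact~\ref{fact:fis} finishes in $\tO(\log n)$ rounds.
\end{proof}

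\begin{proof}[Proof of Theorem~\ref{thm:mm}]
Lemma~\ref{lem:small} gives the bound $\tO(\log\Delta\cdot\log n)$. For the other bound, apply Theorem~\ref{thm:cluster} and Lemma~\ref{lem:large}. Then apply Lemma~\ref{lem:small} to the unmatched nodes, with $\Lambda=2^{O(\sqrt{\log N})}$ in place of $\Delta$.
\end{proof}

\section{Edge Coloring}

\subsection{Splitting with an Exponential Moment Bound}

For a red/blue coloring of the edges, let $\disc(v)$ be the absolute difference between the numbers of red and blue edges at $v$.

\begin{lemma}\label{lem:split}
Let $\theta\ge2$. Let $H$ be a graph with node weights $w_v\ge0$ and maximum degree at most $d$, where $d\ge2\theta\lceil\log\theta\rceil$. In $O(\theta\log^2\theta+\theta\log^* N)$ rounds, one can deterministically color the edges red and blue so that
\[
\sum_vw_v\exp\big(\theta\disc(v)/d\big)\le100\,\theta\sum_vw_v.
\]
\end{lemma}

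We will join edges into longer and longer trails, using the following orientation step. A loop counts twice in the degree and once in the in-degree. We write $z^+=\max\{z,0\}$.

\begin{lemma}\label{lem:orient}
Let $0<\sigma\le\eta\le1/2$. Consider a multigraph, possibly with loops, with node weights $w_v\ge0$ and maximum degree at most $d$. In $O(\sigma d/\eta+\log^* N)$ rounds, one can deterministically orient its edges so that
\[
\sum_vw_v\exp\Big(\sigma\big(\ind(v)-(\tfrac12+\eta)d\big)^+\Big)\le2\sum_vw_v.
\]
\end{lemma}

\begin{proof}
For a partial orientation, let $\phi_v=w_v\exp(\sigma(\ind(v)-(\frac12+\eta)o_v))$, where $o_v$ is the degree of $v$ in the edges oriented so far. We orient all edges without increasing $\sum_v\phi_v$. This suffices, because $o_v\le d$ and $\exp(z^+)\le1+\exp(z)$.

First orient the loops. Then pair up parallel edges as far as possible, and orient the two edges of each pair in opposite directions. No $\phi_v$ increases, and the remaining graph is simple.

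Split each node into $b=\lfloor\eta/\sigma\rfloor$ copies of degree at most $\lceil d/b\rceil\le1+2\sigma d/\eta$, and color the edges of the resulting graph by Fact~\ref{fact:pr}. Each color class has at most $b$ edges at any original node. Go through the classes in order. Orient each edge of the current class toward the endpoint whose value $\phi$ was smaller before this class, breaking ties by identifier.

Suppose that $v$ has $m_v$ edges in the class, and that $i_v$ of them point to $v$. Then $\phi_v$ is multiplied by $\ee^z$, where $z=\sigma(i_v-(\frac12+\eta)m_v)$. Since $|z|\le\sigma m_v\le\eta$, we have
\[
\ee^z\le1+z+z^2\le1+\sigma(i_v-m_v/2).
\]
So $\sum_v\phi_v$ grows by at most $\sigma\sum_{uv}\big(\min\{\phi_u,\phi_v\}-\frac12(\phi_u+\phi_v)\big)\le0$, where the sum is over the edges of the class.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
Put $J=\lceil\log\theta\rceil$, $\eta=1/(2J)$, $\sigma=\theta/d\le\eta$ and $d_j=(\frac12+\eta)^jd$. For $j\le J$ we have $1\le d_j\le\ee\,2^{-j}d$.

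We maintain a partition of the edges into trails. Each trail has two ends, and each end is \emph{open} or \emph{closed}. Before stage $j=0,\dots,J-1$, the trails have length at most $2^j$ and each node holds at most $d_j$ open ends. Initially each edge is a trail with two open ends. Let $c_v$ be the current number of closed ends at $v$.

In stage $j$, form a multigraph with one edge for each trail. An open end is attached to its node, and a closed end to a new node of its own, of weight $0$. Give each original node $v$ the weight $w_v\ee^{\sigma c_v}$, and apply Lemma~\ref{lem:orient} with degree bound $d_j$. Each node $v$ then does two things.
\begin{enumerate}
\item It pairs up its outgoing open ends, and joins the two trails of each pair. If one such end is left over, it is closed.
\item It keeps at most $\lfloor d_{j+1}\rfloor$ of its incoming open ends open, closing as few as possible.
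\end{enumerate}
A trail has only one outgoing end, so it takes part in at most one join, and the maximum length at most doubles. The number $c_v$ grows by at most $(\ind(v)-d_{j+1})^++2$. Hence $\sum_vw_v\ee^{\sigma c_v}$ is multiplied by at most $2\ee^{2\sigma}$.

After the last stage, color each trail alternately red and blue. Each passage of a trail through $v$ contributes one edge of each color, so $\disc(v)\le c_v+d_J$. Since $\sigma d_J\le\ee$,
\[
\sum_vw_v\ee^{\sigma\disc(v)}\le\ee^{\ee}(2\ee^{2\eta})^J\sum_vw_v\le2\ee^{1+\ee}\theta\sum_vw_v\le100\,\theta\sum_vw_v.
\]

In stage $j$, a round on the multigraph costs $O(2^j)$ rounds, and Lemma~\ref{lem:orient} uses $O(J\theta2^{-j}+\log^* N)$ such rounds. Summing over $j<J$ gives the stated time.
\end{proof}

\subsection{Small Degrees}

\begin{lemma}\label{lem:hier}
Let $\eps\in(0,1]$ be a constant. In $\tO(\log\Delta\cdot\log n)$ rounds, one can deterministically partition the edges into $m$ classes of maximum degree at most $(1+\eps)\Delta/m$, where $m$ depends only on $\Delta$ and $N$, and $\Delta/m\le\log^2N$.
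\end{lemma}

\begin{proof}
We may assume that $\log\Delta=O(\log N)$. Put $\theta=\log N\cdot(\log\log N)^2$ and $d_i=2\Delta/2^i$. Level $0$ has one class, the set $E$. As long as $\Delta/2^i>\log^2N$, we split all $2^i$ classes of level $i$ in parallel.

For a class $S$ of level $i$, let $S_0,\dots,S_{i-1}$ be its ancestors, and let $\disc_j(v)$ be the discrepancy at $v$ in the split of $S_j$. Define
\[
\err_S(v)=\sum_{j<i}\disc_j(v)/d_j.
\]
We split $S$ by Lemma~\ref{lem:split}, with degree bound $d_i$ and weights $\exp(\theta\err_S(v))$.

We show by induction that each class $S$ of level $i$ has maximum degree at most $(1+\eps)\Delta/2^i\le d_i$, so that the lemma applies. The splits of its ancestors give $\sum_v\exp(\theta\err_S(v))\le(100\theta)^in$. So for every $v$, and for large $N$,
\[
\err_S(v)\le\frac{\ln N+i\ln(100\theta)}\theta=O\Big(\frac1{\log\log N}\Big)\le\frac\eps2.
\]
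A child of $S_j$ has degree at most $(\deg_{S_j}(v)+\disc_j(v))/2$ at $v$. Therefore
\[
2^i\deg_S(v)\le\Delta+\sum_{j<i}2^j\disc_j(v)=\Delta+2\Delta\err_S(v)\le(1+\eps)\Delta.
\]
There are $O(\log\Delta)$ levels, and each takes $\tO(\log n)$ rounds.
\end{proof}

\subsection{Putting Everything Together}

\begin{proof}[Proof of Theorem~\ref{thm:ec}]
It suffices to use $(3/2+O(\eps))\Delta$ colors, for $\eps\le1$. Apply Lemma~\ref{lem:hier}, and color the classes in parallel by Fact~\ref{fact:32}, with disjoint palettes. The classes have polylogarithmic degree, so the second step takes $\tO(\log n)$ rounds. This uses at most $(3/2+\eps)(1+\eps)\Delta$ colors and proves the bound $\tO(\log\Delta\cdot\log n)$.

For the other bound, put $a=12\log N/\eps$ and $m=\lfloor\eps\Delta/(Da)\rfloor$. If $m=0$, then $\Delta=2^{O(\sqrt{\log N})}$ and we are done. Otherwise, compute the partition of Theorem~\ref{thm:cluster}, and assign each edge to the cluster of its endpoint with the larger identifier. Let $\deg_C(v)$ be the number of edges at $v$ that are assigned to $C$.

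Suppose that $C$ puts each of its edges into one of $m$ classes, uniformly and independently. By~\eqref{eq:bern} and a union bound, with positive probability every node $v$ has at most $(1+\eps)\deg_C(v)/m+a$ of these edges in every class. Each cluster finds such an outcome by exhaustive search. The edges at a node belong to at most $D$ clusters. So each class has maximum degree at most
\[
(1+\eps)\Delta/m+Da\le(1+2\eps)\Delta/m=2^{O(\sqrt{\log N})}.
\]
Color the $m$ classes in parallel by the first algorithm, with disjoint palettes. The total time is $\tO(\log^{3/2} n)$.

Finally, $(3/2+1/6)\Delta\le2\Delta-1$ for $\Delta\ge3$. For $\Delta=2$, Fact~\ref{fact:pr} gives a $(2\Delta-1)$-edge coloring.
\end{proof}

\appendix

\section{The deterministic sampling algorithm of Lemma~\ref{lem:sample}}\label{app:sample}

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
Put $\tau=2^{s/2}$, $\gamma=\eps/100$ and $m=\lceil50s\rceil$. Each node $v$ holds a value $y_v$, initially $1$, and is \emph{frozen} once $y_v\ge\tau$. In each of $m$ steps, every unfrozen node gets a bit $x_v$ and multiplies $y_v$ by $1/2+x_v$. The output $X$ is the set of nodes that are frozen at the end.

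For $A\in\mathcal A$, let $M_A=\sum_{v\in A}y_v$, and let $Q_A$ be the sum of $\sqrt{y_v}$ over the unfrozen nodes of $A$. After $j$ steps, define
\[
\phi_A=\frac{M_A}{|A|}+\frac{|A|}{M_A+\tau/\gamma}+0.97^{-j}\,\frac{Q_A}{|A|}.
\]
Initially $\phi_A\le3$.

\paragraph{One step.} We bound each of the three terms after the step by a polynomial in the bits, and take expectations with $p=1/2$. The first term is affine, and its expectation does not change. The new value of $Q_A$ is at most $\sum_v\sqrt{y_v}\sqrt{1/2+x_v}$, summed over the nodes of $A$ that are unfrozen before the step. On bits this is an affine function, and its expectation is at most $0.97\,Q_A$.

For the second term, put $Z=M_A+\tau/\gamma$, and let $Y=\sum_vy_v(x_v-1/2)$ be the change in $M_A$. Since $|Y|\le Z/2$,
\[
\frac1{Z+Y}\le\frac1Z\Big(1-\frac YZ+\frac{2Y^2}{Z^2}\Big).
\]
We have $\E Y=0$ and $2\E[Y^2]/Z^2\le\tau M_A/(2Z^2)\le\gamma/2$. The terms of degree two in $2Y^2/Z^2$ have nonnegative coefficients, and their total expectation is at most $1/2$. So Lemma~\ref{lem:round}, applied with accuracy $\gamma$ to the sum of all these bounds, finds bits for which $\sum_A\phi_A$ grows by a factor of at most $1+\gamma$. This takes $R\cdot\poly(1/\eps)\cdot\log^* N$ rounds.

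\paragraph{The outcome.} Since $2^{\eps s}\ge400$, at the end we have
\[
\sum_A\phi_A\le3(1+\gamma)^m|\mathcal A|\le3.1\cdot2^{0.73\eps s}|\mathcal A|\le2^{\eps s}|\mathcal A|.
\]
By Markov's inequality, all but a $2^{-\eps s}$ fraction of the sets have $\phi_A\le2^{2\eps s}$. Fix such a set $A$.

The first term gives $|A\cap X|\le M_A/\tau\le2^{(1/2+2\eps)s}\le2^{s'}$. Since $0.97^{50}<1/4$, the third term gives $Q_A\le2^{2\eps s+s-2s}\le1$. So the unfrozen nodes contribute at most $Q_A^2\le1$ to $M_A$. The second term and $|A|>2^{s'}$ give
\[
M_A\ge2^{-2\eps s}|A|-\tau/\gamma>\tau\big(2^{\eps s}-100/\eps\big)>1.
\]
Hence $A$ contains a frozen node.
\end{proof}

\end{document}
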